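# Reducibility and linear stability for quasi-periodically forced wave equations on $\mathbb T^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Klein–Gordon equation on a flat torus of any dimension, with a small time quasi-periodic symmetric perturbation of any order less than two, is reducible to constant coefficients for most frequency vectors. All solutions are then almost periodic and bounded in every Sobolev norm. For $d\ge2$ this was open even for multiplicative potentials. We also construct linearly stable quasi-periodic solutions of forced nonlinear wave equations on $\mathbb T^d$, allowing derivatives in the nonlinearity.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\Gamma$ be a flat torus with dual lattice $\Gamma^*$, let $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, and let $\Omega\subset\mathbb R^n$ be a closed ball. Fix a smooth real potential $V_0$, not necessarily small, with $-\Delta+V_0>0$. We study
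$$u_{tt}-\Delta u+V_0(x)u+W(\omega t)u=0,\qquad x\in\mathbb T^d,\quad\omega\in\Omega. \tag{1}$$
The reducibility problem asks for a quasi-periodic change of variables that makes (1) autonomous.

### Previous results

Eliasson and Kuksin [12] proved reducibility for the Schrödinger equation on the standard torus with a small quasi-periodic potential. The analogous problem for (1), with $d\ge2$, constant $V_0$ and $W=\varepsilon V(\omega t,x)$, is stated as open by Montalto [15]; see also Berti and Bolle [6]. The differences of the unperturbed frequencies are dense in $\mathbb R$, and the usual second Melnikov conditions fail [7, 8]. To my knowledge, the best previous results are the following.

* Eliasson, Grébert and Kuksin obtained *almost* reducibility for analytic potentials; see [11] and the account in [15].
* Montalto [15] proved reducibility for the wave equation on $\mathbb T^d$ perturbed by $a(\omega t)\Delta$ plus an operator of finite rank.
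* Berti, Feola, Procesi and Terracina [8] treated reversible perturbations of order two for $d=1$. Grébert and Paturel [14] treated spheres, where the spectrum lies in separated clusters.
* Bambusi, Langella and Montalto [3] treated general unbounded perturbations of the transport equation on $\mathbb T^d$. There the group velocity is a constant Diophantine vector. Feola, Montalto and Terracina [13] treated traveling water waves in higher dimension, using sublinear dispersion and conservation of momentum.

Quasi-periodic solutions of semilinear wave equations on $\mathbb T^d$ were constructed by multiscale methods by Bourgain [9], Berti–Bolle [6, 7] and Wang [17]. These methods leave linear stability open, as noted in [8, 15]. For nonlinearities with derivatives, see [5] for $d=1$ and [18] for periodic solutions in higher dimension.

### Results

Let $\Psi^r$ denote the smooth families, parametrized by $\varphi\in\mathbb T^n$, of pseudodifferential operators on $\mathbb T^d$ with symbols in $S^r_{1,0}$. We use the topology of the symbol seminorms. Put $\Lambda=(1-\Delta)^{1/2}$ and $H=(-\Delta+V_0)^{1/2}$. By Seeley's theorem [16], $H^t\in\Psi^t$ and $H-\Lambda\in\Psi^0$. In the variables $z_\pm=2^{-1/2}(H^{1/2}u\pm iH^{-1/2}u_t)$, equation (1) becomes
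$$i\dot z=\sigma\big(H+P(\omega t)\big)z,\qquad\sigma=\operatorname{diag}(1,-1), \tag{2}$$
with
$$P=\tfrac12H^{-1/2}WH^{-1/2}\begin{pmatrix}1&1\\1&1\end{pmatrix}. \tag{3}$$

We treat (2) in general. Fix $0\le\mu<1$ and a scalar, symmetric, $\varphi$-independent operator $H>0$ with $H-\Lambda\in\Psi^\mu$. Set
$$\theta=(1-\mu)/4,\qquad\rho=1-\theta/2<1.$$
Let $\mathcal H^s=H^s(\mathbb T^d;\mathbb C^2)$, with Fourier basis $e_a$, where $a=(j,\pm)\in\Gamma^*\times\{\pm\}$. Write $\langle a\rangle=\langle j\rangle=(1+|j|^2)^{1/2}$ and $\sigma_a=\pm1$.

A family $U(\varphi)$ of invertible operators is **admissible** if $U^*\sigma U=\sigma$, if $U^{\pm1}(\varphi)z$ is smooth in $(\varphi,x)$ for smooth $z$, and if
$$\sup_\varphi\|\partial_\varphi^\alpha U^{\pm1}(\varphi)\|_{\mathcal H^{s+\rho|\alpha|}\to\mathcal H^s}<\infty\qquad\text{for all }s\in\mathbb R,\ \alpha\in\mathbb N^n. \tag{4}$$
Admissible families form a group. System (2) is **reducible** if an admissible substitution $z=U(\omega t)w$ turns it into $i\dot w=Aw$, where
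$$Ae_a=\lambda_ae_a,\qquad\lambda_a\in\mathbb R,\qquad|\lambda_a-\sigma_a\langle a\rangle|\le C\langle a\rangle^\rho. \tag{5}$$
In that case every solution with data in $\mathcal H^s$ is a uniform limit of finite sums $\sum c_ae^{-i\lambda_at}U(\omega t)e_a$. So it is almost periodic in $\mathcal H^s$, and $\sup_t\|z(t)\|_{\mathcal H^s}\le C_s\|z(0)\|_{\mathcal H^s}$.

**Theorem 1.** *For every $\delta>0$ there is a neighborhood $\mathcal N$ of $0$ in $\Psi^\mu$ with the following property. For every symmetric $2\times2$ operator $P\in\mathcal N$, system (2) is reducible for all $\omega$ in a compact set $\mathcal G\subset\Omega$ with $|\Omega\setminus\mathcal G|<\delta$.*

*In particular, let $W=\varepsilon W_1$, where $W_1\in\Psi^b$ is symmetric and $b<2$. Then (1) is reducible outside a set of frequencies whose measure tends to $0$ with $\varepsilon$. For the remaining frequencies all solutions are almost periodic, and for every $s$*
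$$\sup_{t\in\mathbb R}\|(u,u_t)(t)\|_{H^{s+1}\times H^s}\le C_s\|(u,u_t)(0)\|_{H^{s+1}\times H^s}.$$
*If $W$ is real, the change of variables can be chosen real, and is then symplectic.*

This covers multiplicative and magnetic potentials. Taking $P$ diagonal covers half-wave equations with perturbations of any order less than one.

**Theorem 2.** *Let $0\le\beta<1$ and $f\in C^\infty(\mathbb T^n\times\mathbb T^d\times\mathbb R;\mathbb R)$. There are compact sets $\mathcal G_\varepsilon\subset\Omega$, with $|\Omega\setminus\mathcal G_\varepsilon|\to0$ as $\varepsilon\to0$, such that for $\omega\in\mathcal G_\varepsilon$ the equation*
$$u_{tt}-\Delta u+V_0(x)u=\varepsilon\Lambda^\beta f(\omega t,x,\Lambda^\beta u) \tag{6}$$
*has a real solution $u_\omega(\omega t,x)$ with $u_\omega\in C^\infty(\mathbb T^n\times\mathbb T^d)$, and $\sup_\omega\|u_\omega\|_{C^2}\to0$. The equation linearized at this solution is reducible. In particular, the solution is linearly stable in every Sobolev space.*

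For $\beta=0$ the new statements are reducibility and stability. Existence on the standard torus is in [6], with less smoothness and only one parameter. For $\beta>0$, existence of quasi-periodic solutions in dimension $d\ge2$ also appears to be new. The endpoint $b=2$ and autonomous nonlinear equations are not treated here.

### Method

As in [1, 2, 3], we first make the perturbation smoothing and then run a KAM iteration with loss of derivatives. Each step needs a new ingredient.

First, the group velocity of a wave fills a sphere, so resonant terms cannot be averaged away. We keep them, as in the Nekhoroshev-type normal forms of [4]. We then show that their time frequencies form a coboundary on $\Gamma^*$, so that one gauge transformation removes their time dependence (§§2–3). The chain argument is related to those of [6, 9], and removing a resonance by a rotation is familiar from [10]. The resulting conjugation need not be close to the identity.

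Second, this construction is discontinuous in $\omega$, so the usual measure estimates are unavailable. We replace them by an estimate on approximate eigenfunctions of the *original* Floquet operator (§4), in the spirit of the elimination of double resonances in localization theory. The iteration can then be run at a single frequency (§5).

### Notation

Put $\nu=n+d$ and $D_\varphi=-i\partial_\varphi$. Tori carry normalized measure, and $\|\cdot\|_s$ is the Sobolev norm on $\mathbb T^n\times\mathbb T^d$. The Floquet operator is
$$K=\omega\cdot D_\varphi+\sigma(H+P).$$
Reducibility means $U^{-1}KU=\omega\cdot D_\varphi+A$.

Call $Q$ *$\sigma$-symmetric* if $\sigma Q$ is symmetric, and call $X$ *$\sigma$-skew* if $iX$ is $\sigma$-symmetric. For a family $F(\varphi)$ with matrix Fourier coefficients $F_{ab}(l)$, set
$$|F|_s=\sum_{l,a,b}\max(\langle l\rangle,\langle a\rangle,\langle b\rangle)^s|F_{ab}(l)|.$$
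We call $F$ *smoothing* if all these norms are finite. Conjugation by an admissible family acts continuously on smoothing families. Throughout, $\gamma>0$ is small.

## 2. Resonant chains

Let $\tau=d\nu+1$. Let $\mathcal D_\gamma$ be the compact set of $\omega\in\Omega$ satisfying the following two conditions.

**(D1)** $|\omega\cdot l|\ge\gamma|l|^{-\tau}$ for $l\in\mathbb Z^n\setminus\{0\}$.

**(D2)** Let $B\ge1$, and let $(l_i,k_i)\in\mathbb Z^n\times\Gamma^*$, $1\le i\le q$, have length at most $B$, with the $k_i$ linearly independent. Let $p\in\operatorname{span}(k_i)$ solve $\omega\cdot l_i+p\cdot k_i=0$ for all $i$. Then $|1-|p||\ge\gamma B^{-\tau}$.

Condition (D2) says that resonant affine subspaces are not tangent to the sphere of group velocities. Since $p$ is linear in $\omega$, integration along rays shows that $\{\omega\in\Omega:|1-|p||<t\}$ has measure at most $Ct$ for $t\le1/2$, uniformly in the $(l_i,k_i)$. Summing over all tuples gives
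$$|\Omega\setminus\mathcal D_\gamma|\le C\gamma.$$

Given $\eta$ and $J_0$, call $(j,j',l)\in\Gamma^*\times\Gamma^*\times\mathbb Z^n$ an **edge** from $j$ to $j'$, with *label* $\kappa=(l,j'-j)$, if $\xi=(j+j')/2$ satisfies
$$|\xi|\ge J_0,\qquad|\kappa|\le\langle\xi\rangle^\eta,\qquad|\omega\cdot l+\langle j'\rangle-\langle j\rangle|\le2\langle\xi\rangle^{-\theta}.$$
The reverse $(j',j,-l)$ of an edge is an edge.

**Lemma 3.** *There are $\eta>0$ and $J_0=J_0(\gamma)$ such that the following holds for $\omega\in\mathcal D_\gamma$. The connected component of $j$ lies within distance $|j|^\rho$ of $j$. Moreover, there is $L:\Gamma^*\to\mathbb Z^n$ with $|L(j)|\le|j|^\rho$ and*
$$l=L(j')-L(j)\quad\text{for every edge }(j,j',l).$$

*Proof.* First consider chains of edges whose vertices lie in a shell $J/2\le|j|\le2J$, with $J$ large. Labels have length at most $B=(3J)^\eta$. Write $X\prec Y$ if $X\le B^CY$, with $C$ depending only on $n,d$. Only finitely many exponents $C$ will occur. We choose $\eta$ small in terms of them and of $\theta$, and then $J_0$ large.

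With $\hat\jmath=j/|j|$, Taylor's formula shows that the label $(l,k)$ of an edge starting at $j$ satisfies
$$|\omega\cdot l+\hat\jmath\cdot k|\prec J^{-\theta}. \tag{7}$$

*Claim.* Suppose a chain in the shell joins $j$ to $j'$, and its labels span $\mathcal E\subset\mathbb R^n\times\mathbb R^d$. Then $|l|\prec|k|$ for all $(l,k)\in\mathcal E$, and $|j'-j|\prec J^{1-\theta}$.

We use induction on $q=\dim\mathcal E\le\nu$. The case $q=0$ is trivial. Take the shortest initial part of the chain whose labels span $\mathcal E$. Without its last edge it has rank $q-1$. By induction, all its edges start at distance $\prec J^{1-\theta}$ from $j$. Hence $\mathcal E$ has a basis of labels $(l_i,k_i)$ which all satisfy (7) at the same point $j$.

Suppose the $k_i$ were dependent. Cramer's rule would give an integer relation $\sum c_ik_i=0$ with $0<\max|c_i|\prec1$. Then $l=\sum c_il_i$ would satisfy $l\ne0$, $|l|\prec1$ and $|\omega\cdot l|\prec J^{-\theta}$, contradicting (D1).

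So the $k_i$ form a basis of a subspace $S\subset\mathbb R^d$. They are lattice vectors, so their Gram determinant is bounded below, and the dual basis of $S$ has length $\prec1$. This proves the first assertion.

Let $\Pi$ be the orthogonal projection onto $S$. Let $p\in S$ be the vector with $\omega\cdot l+p\cdot k=0$ for all $(l,k)\in\mathcal E$. By (7), and by the same argument for the reversed chain,
$$|\Pi\hat\jmath-p|+|\Pi\hat\jmath'-p|\prec J^{-\theta}. \tag{8}$$
Since $|\Pi\hat\jmath|\le1$, condition (D2) forces $1-|p|\ge\gamma B^{-\tau}$. Thus $b=1-|\Pi\hat\jmath|^2$ and $b'=1-|\Pi\hat\jmath'|^2$ satisfy $1\prec b$ and $|b-b'|\prec J^{-\theta}$.

As $j'-j\in S$, the vectors $j,j'$ have the same component orthogonal to $S$. Hence $|j|^2b=|j'|^2b'$, which gives $\big||j|-|j'|\big|\prec J^{1-\theta}$. Now (8) and $j'-j=|j'|\Pi\hat\jmath'-|j|\Pi\hat\jmath$ prove the claim.

By the choice of $\eta$, the sum of the labels of any chain in the shell has length at most $J^\rho$. Every endpoint $j$ of an edge has $|j|\ge J_0/2$. Taking $J=|j|$ and adding one edge at a time, we see that a chain starting at $j$ never leaves the shell.

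For a closed chain, the sum of the labels has the form $(l,0)$, so $l=0$ by the claim. Choose a base point in each component, and let $L(j)$ be the sum of the $l$'s along any chain from the base point to $j$. This is well defined, and the reversed chain gives $|L(j)|\le|j|^\rho$. ∎

## 3. Reducibility modulo smoothing operators

**Lemma 4.** *Let $A$ be symmetric, independent of $\varphi$, and commute with $\sigma$. Suppose $A-\sigma\Lambda:\mathcal H^{s+\rho}\to\mathcal H^s$ is bounded for all $s$. Then $T^{-1}AT$ has the form (5) for a constant admissible $T$. All bounds depend only on those of $A-\sigma\Lambda$.*

*Proof.* On each of the two components, $B=\pm A$ is self-adjoint on $H^1$, with compact resolvent and smooth eigenfunctions. As forms, $B$ lies between $\Lambda\pm C(\Lambda+C')^\rho$. For large $C'$ both are increasing functions of $\Lambda$. By min–max, the eigenvalues of $B$ can be labeled as $\langle j\rangle+O(\langle j\rangle^\rho)$.

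Let $T$ send the exponentials to the corresponding orthonormal eigenfunctions. For $s\in\mathbb N$, the operator $B^s-\Lambda^s$ has order $s-1+\rho<s$, so $\|B^su\|+\|u\|\simeq\|u\|_{H^s}$. Thus $T^{\pm1}$ is bounded on $H^s$. Interpolation and duality give all real $s$. ∎

**Proposition 5.** *Let $\mathcal B\subset\Psi^\mu$ be a bounded set of symmetric operators. For $0<\varepsilon\le1$, $P\in\varepsilon\mathcal B$ and $\omega\in\mathcal D_\gamma$, there is an admissible $U_0$ with*
$$U_0^{-1}KU_0=\omega\cdot D_\varphi+A_0+F_0,$$
*where $A_0$ has the form (5) and $F_0$ is smoothing. The bounds in (4), (5) and on $|F_0|_s$ are uniform in $\varepsilon,P,\omega$. For each $s$, $|F_0|_s\to0$ uniformly as $\varepsilon\to0$.*

*Proof.* **Calculus.** Let $S^r_\delta$ consist of the families $q=(q_\kappa)$, $\kappa=(l,k)\in\mathbb Z^n\times\Gamma^*$, with
$$|\partial_\xi^\alpha q_\kappa(\xi)|\le C_{\alpha,N}\langle\kappa\rangle^{-N}\langle\xi\rangle^{r-\delta|\alpha|}.$$
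We use Weyl quantization:
$$\operatorname{Op}(q)e^{ij\cdot x}=\sum_\kappa q_\kappa(j+k/2)\,e^{il\cdot\varphi}e^{i(j+k)\cdot x}.$$
The case $\delta=1$ gives $\Psi^r$. In this proof $\delta=1-\theta$.

Operators with symbol in $S^r_\delta$ map $\mathcal H^{s+r}$ to $\mathcal H^s$. The symbol of a product has coefficients
$$\sum_{\kappa'+\kappa''=\kappa}q_{\kappa'}(\xi+k''/2)\,\tilde q_{\kappa''}(\xi-k'/2).$$
By Peetre's inequality, orders add under products. By the mean value theorem, the commutator of two diagonal $2\times2$ operators gains $\delta$ orders.

**Homological equation.** Write $K=K_0+Q$, with $K_0=\omega\cdot D_\varphi+\sigma\Lambda$. On the $(\varsigma,\varsigma')$ entry of a symbol, where $\varsigma,\varsigma'=\pm$, the map $[K_0,\cdot]$ is multiplication by
$$\mathsf d_\kappa(\xi)=\omega\cdot l+\varsigma\langle\xi+k/2\rangle-\varsigma'\langle\xi-k/2\rangle.$$
Let $\mathsf w=\langle\xi\rangle/2$ on off-diagonal entries and $\mathsf w=\langle\xi\rangle^{-\theta}$ on diagonal ones. In both cases
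$$|\partial_\xi^\alpha(\mathsf d_\kappa/\mathsf w)|\le C_\alpha\langle\kappa\rangle^{C_\alpha}\langle\xi\rangle^{-\delta|\alpha|}\qquad(\alpha\ne0).$$
Fix an even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Given an entry $q\in S^r_\delta$, the symbols
$$Z=\chi(\mathsf d/\mathsf w)\,q,\qquad X=-\frac{1-\chi(\mathsf d/\mathsf w)}{\mathsf d}\,q \tag{9}$$
solve $[K_0,X]+q=Z$. Here $Z\in S^r_\delta$. Off the diagonal $X\in S_\delta^{r-1}$, and on it $X\in S_\delta^{r+\theta}$. If $q$ is $\sigma$-symmetric, then $Z$ is $\sigma$-symmetric and $X$ is $\sigma$-skew.

**Normal form.** We make two passes. In the first we apply (9) to the off-diagonal entries only, and put $X=0$, $Z=q$ on the diagonal. In the second, $Q$ is diagonal and we apply (9) to the diagonal entries.

In each pass, expand $e^{-X}(K_0+Q)e^X$ formally in commutators, with $X=\sum_{i\ge1}X_i$. Give $Q$ weight $1$ and $X_i$ weight $i$. The terms of weight $i$ are $[K_0,X_i]+Q_i$, where $Q_i$ involves only $Q,X_1,\dots,X_{i-1}$. Define $X_i,Z_i$ by (9) with $q=Q_i$.

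By induction, $Q_i$, $Z_i$ and $[K_0,X_i]$ have order $\mu-2\theta(i-1)$. Indeed, $X_i$ then has order at most $-2\theta i$ in the first pass, and $\delta-2\theta i$ in the second. In both passes, commuting with $X_i$ lowers the order by $2\theta i$.

Let $X$ and $Z$ be the Borel sums of the $X_i$ and $Z_i$, formed by multiplying their symbols by $1-\chi(|\xi|/T_i)$. The $T_i$ grow rapidly and are independent of $\varepsilon,P,\omega$. These cutoffs commute with $[K_0,\cdot]$.

The flow $e^{tX}$, $|t|\le1$, is bounded on every $\mathcal H^s$. In the first pass $X$ is itself bounded. In the second, $X$ is skew-symmetric and $[\Lambda^s,X]\Lambda^{-s}$ is bounded, so the usual energy estimate applies. By Duhamel's formula, each $\varphi$-derivative of the flow loses at most $\mu+\theta\le\rho$ derivatives. Thus $e^X$ is admissible.

Apply Taylor's formula in $t$, to order $N$, to $e^{-tX}(K_0+Q)e^{tX}$. It shows that $\partial_\varphi^\alpha$ of
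$$e^{-X}(K_0+Q)e^X-K_0-Z$$
has order at most $\mu-2\theta N+|\alpha|$. Since $N$ is arbitrary, this difference is smoothing.

After the first pass, the off-diagonal part of $Z$ is supported where $|\omega\cdot l|\ge\langle\xi\rangle$, because $\langle\xi+k/2\rangle+\langle\xi-k/2\rangle\ge2\langle\xi\rangle$. So it is smoothing. We use the diagonal part as $Q$ in the second pass. After the second pass, we move into the remainder all matrix entries of $Z$ with $|\xi|<J_0$ or $|\kappa|>\langle\xi\rangle^\eta$. These too form a smoothing family.

We have now conjugated $K$ to $K_0+Z+F$, with uniform bounds. Here $F$ is smoothing, while $Z$ is symmetric, has order $\mu$ and commutes with $\sigma$. An entry of $Z$ from $j$ to $j'$ with time frequency $l$ vanishes in the $+$ component unless $(j,j',l)$ is an edge. In the $-$ component it vanishes unless $(-j,-j',-l)$ is an edge.

Let $Z^\circ,F^\circ$ be the results of this construction for $P=0$. They are symmetric, independent of $\varphi$, and commute with $\sigma$. The symbols $X_i,Z_i$ depend polynomially on $Q$. For suitable $T_i$, the sums $X,Z$ therefore differ from their values at $P=0$ by $O(\varepsilon)$ in each seminorm. By Duhamel's formula, each matrix entry of $F-F^\circ$ is $O(\varepsilon)$. Since all the norms $|F-F^\circ|_s$ stay bounded, each of them tends to $0$ uniformly.

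**Gauge.** Take $L$ from Lemma 3, and redefine it as $0$ on the components that meet the ball $|j|\le\log(1/\varepsilon)$. These exceptional components lie in $|j|\le C(1+|\log\varepsilon|)$. The Fourier multiplier
$$G(\varphi)=\operatorname{diag}\big(e^{iL(D_x)\cdot\varphi},\,e^{-iL(-D_x)\cdot\varphi}\big)$$
is admissible. By Lemma 3, $G^{-1}ZG=Z(0)$ outside the exceptional components. Conjugation by $G$ gives $\omega\cdot D_\varphi+A+F'$, where
$$A=\sigma\Lambda+G^{-1}(\omega\cdot D_\varphi G)+Z(0)+F^\circ,$$
$$F'=\big(G^{-1}ZG-Z(0)\big)+G^{-1}(F-F^\circ)G+\big(G^{-1}F^\circ G-F^\circ\big).$$
The first term of $F'$ lives on the exceptional components, where it equals $Z(\varphi)-Z(0)$. Its $s$-norm is at most $C_s\varepsilon(1+|\log\varepsilon|)^{C_s}$. The second term tends to $0$. The third involves only entries of $F^\circ$ with $\max(|j|,|j'|)>\log(1/\varepsilon)$, so it also tends to $0$. Finally, apply Lemma 4 to $A$. ∎

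## 4. Level crossings

A **datum** is a triple $(\omega,P,\dot P)$, where $P$ and the components of $\dot P=(\dot P_1,\dots,\dot P_n)$ are symmetric elements of $\Psi^\mu$. The entry $\dot P$ stands for $\partial_\omega P$. It is $0$ in Theorem 1.

For functions on $\mathbb T^n\times\mathbb T^d$, put $[\psi,\psi']=\langle\sigma\psi,\psi'\rangle_{L^2}$. The operators $K$ and $\mathcal V=D_\varphi+\sigma\dot P$ are symmetric for this form. Call a smooth $\psi$ *normalized* if $[\psi,\psi]=\pm1$, and call this number its *sign*. Its *velocity* is
$$v(\psi)=[\mathcal V\psi,\psi]/[\psi,\psi]\in\mathbb R^n.$$
Formally, this is the gradient in $\omega$ of the corresponding eigenvalue. Note that $v(e^{il\cdot\varphi}\psi)=v(\psi)+l$.

Set $s_0=2\nu+7$. A datum has an **$R$-crossing** if there are $E\in\mathbb R$ and normalized $\psi_1,\psi_2$ with
$$\|\psi_i\|_{s_0}\le R,\qquad\|(K-E)\psi_i\|_0<R^{-3s_0},\qquad|v(\psi_1)-v(\psi_2)|_\infty>R^{-1}.$$
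It has a *weak* $R$-crossing if this holds with $2R^{-3s_0}$ and $(2R)^{-1}$ in the last two inequalities. Both conditions are open in the datum, for the norm $\|P\|_*=\sup_\varphi\|P\|_{\mathcal H^1\to\mathcal H^0}$.

**Lemma 6.** *Let $(\omega,P_\omega,\dot P_\omega)$ be a $\|\cdot\|_*$-continuous family of data on a compact set $\mathcal O\subset\Omega$, with*
$$\|\dot P_\omega\|_*\le1,\qquad\|P_{\omega'}-P_\omega-(\omega'-\omega)\cdot\dot P_\omega\|_*\le|\omega'-\omega|^2.$$
*For $R\in2^{\mathbb N}$, the set of $\omega\in\mathcal O$ with a weak $R$-crossing has measure at most $C/R$, where $C=C(n,\Gamma,\Omega)$.*

*Proof.* We may assume that $R$ is large. We may also fix the coordinate in which the velocities differ; let $\mathcal V$ now denote that component. By Fubini's theorem, it suffices to work on a line in that coordinate direction, with parameter $t$.

Put $I=R^{2\nu+1}$. Suppose there are crossings at $t_1,\dots,t_I$ with
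$$R^{-2s_0}\le|t_p-t_q|\le R^{-s_0}\qquad(p\ne q).$$
Denote the associated objects by $K_p,\mathcal V_p,E_p,\psi_i^p$. By symmetry of $K_q$,
$$[(K_q-K_p)\psi_i^p,\psi_i^q]=(E_q-E_p)[\psi_i^p,\psi_i^q]+O(R^{1-3s_0}).$$
Dividing by $t_q-t_p$ gives, for $p\ne q$ and $i=1,2$,
$$[\mathcal V_p\psi_i^p,\psi_i^q]=\frac{E_q-E_p}{t_q-t_p}[\psi_i^p,\psi_i^q]+O(R^{2-s_0}).$$
The quotient is the same for both values of $i$. It therefore cancels in
$$G_{pq}=[\mathcal V_p\psi_1^p,\psi_1^q]\,[\psi_2^p,\psi_2^q]-[\psi_1^p,\psi_1^q]\,[\mathcal V_p\psi_2^p,\psi_2^q].$$
Thus $|G_{pq}|\le CR^{4-s_0}$ for $p\ne q$. On the other hand, $|G_{pp}|$ is the difference of the velocities, so $|G_{pp}|>(2R)^{-1}$.

We show that so large a matrix $G$ cannot be so nearly diagonal. In $L^2\otimes L^2$ we have $G_{pq}=\langle\Xi_p,\psi_1^q\otimes\psi_2^q\rangle$, with $\|\Xi_p\|\le4R^2$. Let $\Pi$ project both factors onto Fourier modes of length at most $R$. Its rank is at most $CR^{2\nu}<I$, and
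$$\|(1-\Pi)(\psi_1^q\otimes\psi_2^q)\|\le2R^{2-s_0}.$$
Choose $c_q$ with $\Pi\sum c_q\psi_1^q\otimes\psi_2^q=0$ and $\max|c_q|=|c_p|=1$. Then $|\sum_q\bar c_qG_{pq}|\le8IR^{4-s_0}$. Hence
$$(2R)^{-1}<|G_{pp}|\le CIR^{4-s_0}=CR^{-2},$$
a contradiction.

So in each interval of length $R^{-s_0}$, the crossings are covered by at most $I$ intervals of length $2R^{-2s_0}$. Their relative measure is at most $2IR^{-s_0}\le1/R$. ∎

Call a datum **good** if $\omega\in\mathcal D_\gamma$ and there is no $R$-crossing for any $R\in2^{\mathbb N}$ with $R\ge1/\gamma$.

**Lemma 7.** *Consider a good datum with $P,\dot P$ small, and let $R\ge1/\gamma$ be real. Suppose that normalized $\psi_1,\psi_2$ and real $E_1,E_2$ satisfy*
$$\|\psi_i\|_{s_0}\le R,\qquad\|(K-E_i)\psi_i\|_0\le R^{-4s_0},\qquad|E_1-E_2|\le R^{-4s_0}.$$
*Then $|v(\psi_1)-v(\psi_2)|_\infty\le1/R$, and $\psi_1,\psi_2$ have the same sign.*

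*Proof.* For the first statement, take $E=E_2$ and round $R$ up to a power of two.

For the second, write $K=\omega\cdot\mathcal V+\sigma\Theta$, where $\Theta=H+P-\omega\cdot\dot P$. For small $P,\dot P$ we have $\Theta\ge c_0>0$, with $c_0$ depending only on $H$. Moreover,
$$E_i=\omega\cdot v(\psi_i)+\frac{\langle\Theta\psi_i,\psi_i\rangle}{[\psi_i,\psi_i]}+O(R^{1-4s_0}).$$
Since $\|\psi_i\|_0\ge1$, opposite signs would give $2c_0\le C/R$. This is false for small $\gamma$. ∎

## 5. The KAM iteration

We use the following elementary fact twice. Let $N_k=N_0^{(3/2)^k}$, $q\ge0$ and $m=2q+2$. Consider, for nonnegative $t_k$, the inequality
$$t_{k+1}\le C_pN_k^{-p}+CN_k^qt_k^2. \tag{10}$$

**(a)** If (10) holds with $p=2m$ and $N_0$ is large, then $t_k\le N_k^{-m}$ implies $t_{k+1}\le N_{k+1}^{-m}$.

**(b)** If $t_k\le N_k^{-m}$ for all $k$, and (10) holds for all $p$, then $t_k=O(N_k^{-p})$ for all $p$.

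Part (a) is immediate. For (b), any decay exponent $m'\ge m$ improves to $(4m'-2q)/3\ge m'+2/3$.

**Proposition 8.** *Given $\gamma$ and a bounded set $\mathcal B$ as above, there is $\varepsilon_0>0$ with the following property. If a datum is good and $P,\dot P_i\in\varepsilon\mathcal B$ with $\varepsilon\le\varepsilon_0$, then (2) is reducible. The bounds in (4) and (5) are uniform over such data.*

*Proof.* Start from Proposition 5. Constants may depend on $\gamma$ and $\mathcal B$, but not on $\varepsilon$. Put
$$M=4s_0^2,\qquad\tau_1=4s_0(s_0+1),\qquad q=\tau_1+\nu,\qquad m=2q+2.$$

**Step 1: centering the velocities.** The functions $\psi_a=U_0e_a$ are normalized with sign $\sigma_a$, and $|v(\psi_a)|\le C\langle a\rangle^\rho$. Since $\sum_a\langle a\rangle^{-d-1}<\infty$, for a fixed small $c>0$ there is $y\in[0,1]$ with
$$\operatorname{dist}\big(\sigma_av_i(\psi_a)-y,\mathbb Z\big)\ge c\langle a\rangle^{-d-1}\qquad\text{for all }a,i.$$
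Choose $l_a\in\mathbb Z^n$ with $\sigma_a(v(\psi_a)+l_a)\in(y,y+1)^n$. Replace $U_0$ by $U_0\operatorname{diag}(e^{il_a\cdot\varphi})$, so that $\lambda_a$ becomes $\lambda_a+\omega\cdot l_a$. As $|l_a|\le C\langle a\rangle^\rho$, the conclusions of Proposition 5 persist. In addition,
$$|l+v(\psi_a)-v(\psi_b)|_\infty\ge c\langle a\rangle^{-d-1}\qquad(\sigma_a=\sigma_b,\ l\ne0). \tag{11}$$

We deduce the following. For each $C_1$ there is $c_1>0$ such that, for $\varepsilon$ small in terms of $C_1$,
$$|\omega\cdot l+\lambda_a-\lambda_b|>c_1J^{-M} \tag{12}$$
whenever $J\ge1$, $\sigma_a=\sigma_b$, $0<|l|\le C_1J$ and $J/C_1\le\langle a\rangle,\langle b\rangle\le C_1J$.

Indeed, take $R=C_2J^{s_0}$ with $C_2$ large. The functions $e^{il\cdot\varphi}\psi_a$ and $\psi_b$ have $s_0$-norm at most $R$, and $1/R<c\langle a\rangle^{-d-1}$. They are approximate eigenfunctions with eigenvalues $\omega\cdot l+\lambda_a$ and $\lambda_b$. The errors are at most $C|F_0|_MJ^{-M}\le R^{-4s_0}$. Lemma 7 and (11) now give (12), with $c_1=C_2^{-4s_0}$.

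**Step 2: the inductive hypotheses.** Let $\Pi_kF$ retain the entries of $F$ with $\langle l\rangle,\langle a\rangle,\langle b\rangle\le N_k$. We construct $U_k=U_0\Phi_k$, where $\Phi_k=e^{X_0}\cdots e^{X_{k-1}}$, such that
$$U_k^{-1}KU_k=\omega\cdot D_\varphi+A_k+F_k,\qquad A_k=A_0+Y_k,\qquad Y_k=\sum_{i<k}Z_i.$$
Here $X_i=\Pi_iX_i$ is $\sigma$-skew. The operator $Z_i=\Pi_iZ_i$ is symmetric, independent of $\varphi$, and commutes with $\sigma$. We require
$$|F_k|_0\le N_k^{-m},\qquad|F_k|_{8m}\le N_k^{6m},\qquad|X_i|_0,\ |Z_i|_0\le N_i^{q-m}\quad(i<k). \tag{13}$$
We shall choose $N_0$ large, and then $\varepsilon_0$ so small that (12) holds and (13) holds for $k=0$.

We have $|FG|_0\le|F|_0|G|_0$ and $|FG|_s\le C_s(|F|_s|G|_0+|F|_0|G|_s)$. Also $|e^{\pm X}-1|_s\le C_s|X|_s$ if $|X|_0\le1$. Thus (13) implies
$$|\Phi_k^{\pm1}-1|_M+|Y_k|_M\le C/N_0\le1.$$
Consequently, the constants in the next step do not depend on $k$ or $N_0$.

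**Step 3: no small divisors occur.** The space spanned by the $e_a$ with $\langle a\rangle\le N_k$ is invariant under $A_k$ and $\sigma$. Let $e,e'$ be unit joint eigenvectors in it, with $A_k$-eigenvalues $\lambda,\lambda'$. Let $\langle l\rangle\le N_k$, and assume that $l\ne0$ or that the signs of $e,e'$ differ. We claim that
$$|\omega\cdot l+\lambda-\lambda'|>N_k^{-\tau_1}. \tag{14}$$

Suppose not. The normalized functions $e^{il\cdot\varphi}U_ke$ and $U_ke'$ have $s_0$-norm at most $CN_k^{s_0}$. They are approximate eigenfunctions with error at most $C|F_k|_0$. Apply Lemma 7 with $R=N_k^{s_0+1}$. It shows that the signs agree, so $l\ne0$, and that
$$|l|\le C+|v(U_ke)|+|v(U_ke')|.$$

Put $J=\max(\langle\lambda\rangle,\langle\lambda'\rangle)\le CN_k$. The equation $A_ke=\lambda e$ gives $\|e\|_{\mathcal H^1}\le C\langle\lambda\rangle$. Hence $|v(U_ke)|\le C\|e\|_{\mathcal H^\rho}\le CJ^\rho$, and likewise for $e'$. It follows that $|l|+|\lambda-\lambda'|\le CJ^\rho$. Since $\rho<1$, both $\langle\lambda\rangle$ and $\langle\lambda'\rangle$ are at least $J/C$.

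The eigenvalue equation also gives $\langle\lambda\rangle\|e\|_{\mathcal H^{-r-1}}\le C\|e\|_{\mathcal H^{-r}}$ for $0\le r<M$. Therefore
$$\|(A_0-\lambda)e\|=\|Y_ke\|\le|Y_k|_M\|e\|_{\mathcal H^{-M}}\le CN_0^{-1}J^{-M}.$$
The same holds for $e'$. So there are $a,b$ of equal sign with
$$|\lambda_a-\lambda|+|\lambda_b-\lambda'|\le CN_0^{-1}J^{-M}.$$
They satisfy the hypotheses of (12), with a constant $C_1$ independent of $k$, $N_0$ and $\varepsilon$. Since $\tau_1\ge M+1$ and $J\le CN_k$, we get
$$c_1J^{-M}<N_k^{-\tau_1}+CN_0^{-1}J^{-M}\le C'N_0^{-1}J^{-M}.$$
This is false for large $N_0$, which proves (14).

**Step 4: the iteration.** Let $Z_k$ be the part of $\Pi_kF_k$ with $l=0$ and $\sigma_a=\sigma_b$. It is symmetric because $F_k$ is $\sigma$-symmetric. Put $G_k=Z_k-\Pi_kF_k$. By (14), we can solve
$$[\omega\cdot D_\varphi+A_k,X_k]=G_k$$
by division in a joint eigenbasis. The solution is $\sigma$-skew, and $X_k=\Pi_kX_k$. Hilbert–Schmidt norms do not depend on the basis, and there are at most $CN_k^{n+2d}$ entries. Hence $|X_k|_0\le N_k^q|F_k|_0$.

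Conjugating by $e^{X_k}$ gives the new remainder
$$F_{k+1}=(1-\Pi_k)F_k+\big(e^{-X_k}F_ke^{X_k}-F_k\big)+\int_0^1\big(e^{-tX_k}G_ke^{tX_k}-G_k\big)\,dt.$$
Using $|X_k|_s\le N_k^s$, we obtain for every $s$
$$|F_{k+1}|_0\le N_k^{-s}|F_k|_s+CN_k^q|F_k|_0^2,\qquad|F_{k+1}|_s\le C_s\big(|F_k|_s+N_k^s\big).$$
With $s=8m$, these inequalities and (a) give (13) at step $k+1$.

For every $s>0$, the second inequality shows that $N_k^{-3s/4}|F_k|_s$ is bounded, since $N_{k+1}^{3s/4}=N_k^{9s/8}$. The first inequality and (b) then give $|F_k|_0=O(N_k^{-p})$ for all $p$. Hence $\sum_k(|X_k|_s+|Z_k|_s)<\infty$ for every $s$, with uniform bounds.

Thus $\Phi_k^{\pm1}-1$ and $Y_k$ converge to smoothing families. The admissible family $U_0\Phi_\infty$ conjugates $K$ to $\omega\cdot D_\varphi+A_0+Y_\infty$. Lemma 4 completes the proof. ∎

**Corollary 9.** *For every small $\gamma$ and every $p\in\mathbb N$, there are a neighborhood $\mathcal N$ of $0$ in $\Psi^\mu$ and a constant $C$ with the following property. Every good datum with $P,\dot P_i\in\mathcal N$ is reducible, and $C$ bounds the constant in (5) and the norms in (4) for $|s|,|\alpha|\le p$.*

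*Proof.* Otherwise, for each $k$ there is a good datum for which the conclusion fails with $C=k$, and these data can be chosen so that $k(P^{(k)},\dot P^{(k)})\to0$. The components of this null sequence form a bounded set $\mathcal B$. Proposition 8 with $\varepsilon=1/k$ gives a contradiction. ∎

**Proof of Theorem 1.** Take $\dot P=0$. The good frequencies form a compact set. By Lemma 6, its complement has measure at most
$$C\gamma+\sum_{R\in2^{\mathbb N},\ R\ge1/\gamma}C/R\le C'\gamma.$$
Choose $\gamma$ with $C'\gamma<\delta$, and apply Corollary 9.

If $W$ is real, then $K$ anticommutes with the conjugation $\mathcal C(z_+,z_-)=(\bar z_-,\bar z_+)$. In Lemma 4, choose the eigenbasis of the $-$ component conjugate to that of the $+$ component. Every other transformation then commutes with $\mathcal C$ by construction: the cutoffs are even, the two entries of $G$ are conjugate, $v(\mathcal C\psi)=-v(\psi)$, and the homological equations respect the symmetry. Hence $U$ commutes with $\mathcal C$. ∎

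## 6. The nonlinear equation

In the unknown $y=\Lambda^\beta u$, a function on $\mathbb T^n\times\mathbb T^d$, equation (6) reads
$$\mathcal F(y):=\mathcal My-\varepsilon f(\cdot,y)=0,\qquad\mathcal M=\Lambda^{-\beta}\big((\omega\cdot\partial_\varphi)^2+H^2\big)\Lambda^{-\beta}.$$
Its linearizations have the form $\mathcal L=\mathcal M+V$, with $V$ a real function. They correspond to (1) with $W=\Lambda^\beta V\Lambda^\beta$. Let $P[V]$ be the associated operator (3), and take $\mu=\beta$. The map $V\mapsto P[V]$ is linear and continuous from $C^\infty$ to $\Psi^\mu$. Call $(\omega,V,\dot V)$ good if $(\omega,P[V],P[\dot V])$ is good.

A Nash–Moser scheme requires tame estimates in all Sobolev norms. We derive them from finitely many of the bounds (4), using $\rho<1$.

**Lemma 10.** *Given $\gamma$, there are an integer $r\ge\nu+2$ and $\delta_0\in(0,1]$ with the following property. If $(\omega,V,\dot V)$ is good, with $V,\dot V$ smooth and real and $\|V\|_r,\|\dot V\|_r\le\delta_0$, then $\mathcal L$ is invertible on $C^\infty$, and*
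$$\|\mathcal L^{-1}g\|_s\le C_s\big(\|g\|_{s+r}+\|V\|_{s+r}\|g\|_r\big)\qquad(s\ge0). \tag{15}$$

*Proof.* Put $M_1=2M+2$, and fix an integer $p_0$ with $(1-\rho)p_0\ge M_1+\nu$. We use (4) only for a fixed bounded range of indices. By Corollary 9, these bounds are uniform if $r$ is large and $\delta_0$ is small.

**The Green function.** The function $\psi=e^{il\cdot\varphi}Ue_a$ is an eigenfunction of $K$ with eigenvalue $E=\omega\cdot l+\lambda_a$. The function $\mathcal C\psi$ has eigenvalue $-E$ and the opposite sign. Lemma 7, with $R=C(\langle l\rangle+\langle a\rangle)^{s_0}$, gives
$$|\omega\cdot l+\lambda_a|\ge c(\langle l\rangle+\langle a\rangle)^{-M}.$$
So $K^{-1}=U(\omega\cdot D_\varphi+A)^{-1}U^{-1}$ exists on $C^\infty$, and so does
$$\mathcal L^{-1}=\tfrac12\Lambda^\beta H^{-1/2}\begin{pmatrix}1&1\end{pmatrix}K^{-1}\begin{pmatrix}1\\-1\end{pmatrix}H^{-1/2}\Lambda^\beta.$$

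Fix $\kappa=(l,j)$. Put $N=\langle\kappa\rangle$, $e_\kappa=e^{i(l\cdot\varphi+j\cdot x)}$ and $G=\mathcal L^{-1}e_\kappa$. We have
$$e^{-il\cdot\varphi}K^{-1}e^{il\cdot\varphi}=U\big(\omega\cdot(D_\varphi+l)+A\big)^{-1}U^{-1}.$$
The middle factor commutes with $\partial_\varphi$ and $\Lambda$, and has norm at most $CN^M$ from $H^M$ to $L^2$. Each $\varphi$-derivative of $U^{\pm1}$ loses $\rho$ space derivatives. The two outer factors in $\mathcal L^{-1}$ have order at most one. Leibniz's rule therefore gives
$$\|\langle D_\varphi-l\rangle^pG\|_0\le CN^{M_1+\rho p},\qquad p=0,\dots,p_0. \tag{16}$$
In particular, $w=\mathcal L^{-1}g$ satisfies $\|w\|_0\le C\|g\|_{M_1+\nu}$.

**High norms.** Put $|w|_{(s)}=\sup_\kappa\langle\kappa\rangle^s|\hat w(\kappa)|$ and $\zeta=1-\beta$. We claim that for $s\ge\nu+1$,
$$|w|_{(s)}\le C_s\Big(\|g\|_{s+M_1}+|w|_{(s-\zeta)}+\big(1+\|V\|_{s+M_1+\nu}\big)\|w\|_0\Big). \tag{17}$$
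We bound $N^s|\hat w(\kappa)|$ in two regions, defined by a small constant $c>0$.

Suppose first that $|l|\le cN$. Then $\mathcal L$ is the sum of $V+\Lambda^{-\beta}(V_0-1)\Lambda^{-\beta}$ and a Fourier multiplier whose value at $\kappa$ is
$$\langle j\rangle^{-2\beta}\big(\langle j\rangle^2-(\omega\cdot l)^2\big)\ge c'N^\zeta.$$
Take the $\kappa$-th Fourier coefficient of $\mathcal Lw=g$. Splitting the convolutions with $\hat V$ and $\hat V_0$ at frequency $N/2$ gives the required bound.

Suppose now that $|l|>cN$. Let $\Pi$ project onto time frequencies $|l'|\ge|l|/2$. It commutes with $\mathcal M$, so $\mathcal L\Pi G=e_\kappa+[V,\Pi]G$. By symmetry of $\mathcal L$,
$$\hat w(\kappa)=\langle g,\Pi G\rangle-\langle w,[V,\Pi]G\rangle.$$
The first term is at most $C_sN^{-s}\|g\|_{s+M_1}$.

For the second, write $V=V_1+V_2$, where $V_1$ contains the time frequencies of length at most $|l|/4$. Then $\|V_2\|_{L^\infty}\le C_sN^{-s-M_1}\|V\|_{s+M_1+\nu}$, which accounts for the last term of (17).

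The commutator $[V_1,\Pi]$ only connects time frequencies in the annulus $|l|/4\le|l'|\le3|l|/4$. By (16) with $p=p_0$, the part of $G$ in this annulus has norm at most $CN^{-\nu}$. The part of $w$ there has norm at most $C_sN^{-s+\zeta+\nu/2}|w|_{(s-\zeta)}$. Since $\zeta\le\nu/2$, this proves (17).

As $w$ is smooth, interpolation between $|w|_{(s)}$ and $\|w\|_0$ absorbs the term $|w|_{(s-\zeta)}$. Finally, $\|w\|_s\le C|w|_{(s+\nu+1)}$ gives (15) for large $r$. ∎

### Dependence on the frequency

A *jet* on a compact set $\mathcal O\subset\Omega$ is a family $(y_\omega,\dot y_\omega)$ of smooth functions. Let $\|y\|_s^\sharp$ be the least constant that bounds, for all distinct $\omega,\omega'\in\mathcal O$ and with $h=\omega'-\omega$,
$$\|y_\omega\|_s,\quad\|\dot y_\omega\|_s,\quad\frac{\|y_{\omega'}-y_\omega\|_s+\|\dot y_{\omega'}-\dot y_\omega\|_s}{|h|},\quad\frac{\|y_{\omega'}-y_\omega-h\cdot\dot y_\omega\|_s}{|h|^2}.$$
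These are the Whitney $C^{1,1}$ norms. Jets are multiplied and composed by the Leibniz and chain rules. By Taylor's formula, the usual tame product and Moser estimates hold in these norms (see also [1]). Namely, for $s\ge\nu$,
$$\|yw\|_s^\sharp\le C_s\big(\|y\|_s^\sharp\|w\|_\nu^\sharp+\|y\|_\nu^\sharp\|w\|_s^\sharp\big),$$
and $\|f(\cdot,y)\|_s^\sharp\le C_s(1+\|y\|_s^\sharp)$ if $\|y\|_\nu^\sharp\le1$.

Suppose Lemma 10 applies at every point of $\mathcal O$. Define the jet $w=\mathcal L^{-1}g$ by $\dot w=\mathcal L^{-1}(\dot g-\dot{\mathcal L}w)$. With primes denoting values at $\omega'$,
$$\mathcal L'(w'-w)=g'-g-(\mathcal L'-\mathcal L)w,$$
$$\mathcal L'(w'-w-h\cdot\dot w)=(g'-g-h\cdot\dot g)-(\mathcal L'-\mathcal L-h\cdot\dot{\mathcal L})w-(\mathcal L'-\mathcal L)\,h\cdot\dot w.$$
The first identity also applies to $\dot w$, with $\dot g-\dot{\mathcal L}w$ in place of $g$. Applying (15) at most three times shows that, after enlarging $r$, estimate (15) holds in the norms $\|\cdot\|^\sharp$ whenever $\|V\|_r^\sharp\le\delta_0$.

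### Proof of Theorem 2

**Iteration.** Fix $\gamma$. Take $q=2r$ and $m=4r+2$ in (10). We choose $N_0\ge1/\gamma$ large, and then $\varepsilon$ small. Let $S_k$ project onto the Fourier modes with $\langle\kappa\rangle\le N_k$.

Start with $y_0=0$ and $\mathcal O_{-1}=\Omega$. Given a real jet $y_k$ on $\mathcal O_{k-1}$, put $V_k=-\varepsilon\,\partial_yf(\cdot,y_k)$ and $\mathcal L_k=\mathcal M+V_k$. Let $\mathcal O_k\subset\mathcal O_{k-1}$ be the compact set where $(\omega,V_k,\dot V_k)$ is good. On $\mathcal O_k$ define
$$w_k=-\mathcal L_k^{-1}\mathcal F(y_k),\qquad y_{k+1}=y_k+S_kw_k.$$
We prove by induction that
$$t_k:=\|\mathcal F(y_k)\|_{2r}^\sharp\le N_k^{-m},\qquad\|y_{i+1}-y_i\|_{2r+2}^\sharp\le N_i^{-1}\quad(i<k). \tag{18}$$
This holds for $k=0$, since $t_0\le C\varepsilon$.

Assume (18). Then $\|y_k\|_{2r+2}^\sharp\le2/N_0$ and $\|V_k\|_{2r+2}^\sharp\le C\varepsilon\le\delta_0$, so $w_k$ is defined. By (15), $\|w_k\|_r^\sharp\le Ct_k$. Hence
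$$\|S_kw_k\|_{2r+2}^\sharp\le CN_k^{r+2}t_k\le N_k^{-1}.$$
The Fourier support of $y_k$ lies in $\langle\kappa\rangle\le N_k^{2/3}$. So (15) also gives
$$\|w_k\|_s^\sharp\le C_s\big(1+\|y_k\|_{s+r+2}^\sharp\big)\le C_sN_k^{2s/3}.$$
Now $\mathcal F(y_{k+1})$ is the sum of $-\mathcal L_k(1-S_k)w_k$ and a quadratic Taylor remainder in $S_kw_k$. Therefore, for all $s\ge2r+2$,
$$t_{k+1}\le C_sN_k^{2r+2-s/3}+CN_k^{2r}t_k^2,$$
with constants independent of $N_0$. This is (10), so (a) closes the induction.

By (b), $t_k=O(N_k^{-p})$ for all $p$. Hence on $\mathcal G=\bigcap_k\mathcal O_k$, the jets $y_k$ converge in every norm to a smooth real solution $y$, with $\|y\|_{2r+2}\le2\gamma$.

**Stability.** Having an $R$-crossing is an open condition. So for $\omega\in\mathcal G$, the limit of the good data $(\omega,V_k,\dot V_k)$ is good. By Corollary 9, the equation linearized at $u=\Lambda^{-\beta}y$ is reducible.

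**Measure.** Let $\omega\in\mathcal D_\gamma\setminus\mathcal G$. Then for some $k$ we have $\omega\in\mathcal O_{k-1}$, and the $k$-th datum has an $R$-crossing with $R\in2^{\mathbb N}$, $R\ge1/\gamma$.

Let $k(R)\le C\log R$ be the least index with $N_{k(R)}\ge R^{4s_0}$. If $k>k(R)$, then by (18) the data at steps $k$ and $k(R)$ differ by at most $C\varepsilon R^{-4s_0}$ in $\|\cdot\|_*$. The same $E,\psi_1,\psi_2$ therefore give a weak $R$-crossing at step $k(R)$.

In all cases, there is a weak $R$-crossing at some step $k\le k(R)$. Lemma 6 applies to each of these families and gives
$$|\Omega\setminus\mathcal G|\le C\gamma+\sum_{R\in2^{\mathbb N},\ R\ge1/\gamma}\frac{C\log R}{R}\le C'\gamma\log(1/\gamma),$$
with $C'$ independent of $\gamma$. Letting $\gamma=\gamma(\varepsilon)\to0$ sufficiently slowly proves the theorem. ∎
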